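\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\C{{\bf C}}
\def\P{{\bf P}}
\def\F{{\bf F}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\title{Hyper-K\"ahler fourfolds and vector bundles in genus four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42, 14H60, 14N07}

\begin{document}

\begin{abstract}
Let $C$ be a general curve of genus $4$. We prove that the secant lines to $\SU_C(2)\subset\P^{15}$ through a general point form a hyper-K\"ahler fourfold. This gives an explicit locally complete family: the general fourfold of $K3^{[2]}$-type with a polarization of square $6$ and divisibility $1$ is obtained in this way.
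\end{abstract}

\maketitle

\section{Introduction}

A hyper-K\"ahler manifold is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. Polarized hyper-K\"ahler fourfolds of $K3^{[2]}$-type have irreducible $20$-dimensional moduli spaces. These are indexed by the Beauville--Bogomolov square of the polarization and by its divisibility, which is $1$ or $2$ (see \cite{deb}, \S3).

A basic problem is to describe the general member of such a moduli space by projective geometry. Four constructions are classical:
\begin{enumerate}
\item varieties of lines on cubic fourfolds, of square $6$ and divisibility $2$ (Beauville and Donagi, \cite{bd});
\item varieties of sums of powers of cubic fourfolds, of square $38$ and divisibility $2$ (Iliev and Ranestad, \cite{ir});
\item double EPW sextics, of square $2$ and divisibility $1$ (O'Grady, \cite{og});
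\item zero loci of a $3$-form in $G(6,10)$, of square $22$ and divisibility $2$ (Debarre and Voisin, \cite{dv}).
\end{enumerate}
For locally complete families in higher dimensions, see \cite{llsvs}, \cite{ikkr} and \cite{blm}; for generalized Kummer type, see \cite{grs}.

The fourfolds of square $6$ and divisibility $1$ lie in $\P^{14}$ and have the same Hilbert polynomial as those of Beauville and Donagi. Piroddi, R\'ios Ortiz, Rojas and Song proved in \cite{prrs} that a unique cubic, the \emph{Coble cubic}, is singular along a general one. We know of no published construction of these fourfolds, and the purpose of this paper is to give one. It comes from vector bundles on curves.

Let $C$ be a nonhyperelliptic curve of genus $4$ with no vanishing theta-null. The moduli space $Z=\SU_C(2)$ of semistable bundles of rank $2$ with trivial determinant is a Fano variety of dimension $9$ and index $4$. It is embedded in $|2\Theta|=\P^{15}$. For $p\in\P^{15}$, we let
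$$X_p\subset\P^{14}$$
be the closure, in the space of lines through $p$, of the set of lines which meet $Z$ in two distinct points.

\begin{theo}\label{th1}
For $p$ general, $X_p$ is a smooth hyper-K\"ahler fourfold of degree $108$, embedded in $\P^{14}$ by a complete linear system $|h|$.
\end{theo}

The pairs $(C,p)$ depend on $9+15=24$ parameters. Our second result says that they give all the moduli. Recall that Oxbury and Pauly found in \cite{op} a quartic $Q\subset\P^{15}$ singular along $Z$.

\begin{theo}\label{th2}
For $(C,p)$ general, $X_p$ is of $K3^{[2]}$-type, and $h$ has square $6$ and divisibility $1$. Conversely, a general polarized fourfold with these invariants is isomorphic to $(X_p,h)$ for a $4$-dimensional family of pairs $(C,p)$. Its Coble cubic is the section of the first polar of $Q$ at $p$ by the polar hyperplane of $p$.
\end{theo}

Like the varieties of \cite{ir}, the fourfold $X_p$ parametrizes the shortest decompositions of a vector as a sum of points of a cone. It is therefore a zero locus in a Hilbert scheme, and adjunction shows that $c_1(X_p)=0$ (section \ref{s2}). The rest is governed by the singular locus of $Z$, which is the Kummer variety of $C$. It determines a curve $\Gamma\subset X_p$ whose double cover is a complete intersection in the Jacobian (section \ref{s3}). This curve spans $\P^{14}$, and a Riemann--Roch computation then forces $\chi(\cO_{X_p})\ge3$ (section \ref{s4}). It lies on at most $20$ quadrics, and this bounds the fibers of the moduli map (section \ref{s5}).

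\begin{rema}
To identify the deformation type, we use the recent theorem of Fu, Wang and Zheng that a hyper-K\"ahler fourfold with $b_2=23$ is of $K3^{[2]}$-type (\cite{fwz}). Theorem \ref{th1}, the equality $b_2(X_p)=23$ and the local completeness of the family do not depend on it.
\end{rema}

\noindent{\bf Notation.} We work over $\C$, and $\P(W)$ is the space of lines in $W$. We write $J$ for the Jacobian of $C$ and $J^0$ for $J\smallsetminus J[2]$. The two trigonal line bundles on $C$ are $g_1$ and $g_2$; they are distinct, and $g_1\otimes g_2\simeq\omega_C$. The hyperplane bundle of $\P^{15}$, its class, and their pull-backs are all denoted by $H$.

\section{The moduli space $Z$ and the fourfold $X_p$}\label{s2}

Put $V=H^0(\Pic^3(C),\cO(2\Theta))$, a vector space of dimension $16$. We will use the following known facts.

\smallskip
(a) The map $E\mapsto\{M\mid H^0(E\otimes M)\ne0\}$ is an embedding $Z\subset\P(V)$ (\cite{be2}, \cite{bv}, \cite{vgi}). The variety $Z$ is locally factorial, $H$ is the determinant line bundle, it generates $\Pic(Z)$, and $\omega_Z=H^{-4}$ (\cite{dn}).

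\smallskip
(b) The singular locus of $Z$ is the Kummer variety $K=J/\pm1$. The map $J\to K\subset\P(V)$, $L\mapsto L\oplus L^{-1}$, is given by the complete linear system of second order theta functions. Since no even theta constant vanishes, $K$ lies on no quadric (see \cite{be2}).

\smallskip
(c) Let $L\in J^0$ and $W_\pm=H^1(L^{\pm2})\simeq\C^3$. A Luna slice at $L\oplus L^{-1}$ is $H^1(\cO_C)\oplus W_+\oplus W_-$, with the action of $\C^*$ of weights $0,1,-1$. Thus $Z$ is locally isomorphic to $\C^4\times Y$, where $Y\subset W_+\otimes W_-$ is the cone of tensors of rank $\le1$. At the $256$ points coming from $J[2]$, the Zariski tangent space of $Z$ has dimension $14$ (\cite{la}).

\smallskip
(d) There is a unique Heisenberg-invariant quartic $Q\subset\P(V)$ which is singular along $Z$ (\cite{op}).

\smallskip
Let $p\notin Q$, and denote also by $p$ a vector with $Q(p)=1$ lifting it. The polar hyperplane $\Pi$ of $p$ does not contain $p$, and we identify it with the space of lines through $p$. For $[v]\in\Pi$, we have
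\begin{equation}\label{quartic}
Q(tp+v)=t^4+q(v)t^2+c(v)t+d(v),
\end{equation}
with $q$, $c$, $d$ of degrees $2$, $3$, $4$. The cubic $c$ is the restriction to $\Pi$ of the first polar of $Q$ at $p$.

In this section we prove the following. We will see in section \ref{s3} that $X_p$ is nonempty and connected.

\begin{prop}\label{smooth}
Let $p$ be general.

{\rm 1)} The variety $X_p\subset\Pi$ is smooth of pure dimension $4$, its canonical bundle is torsion, and the cubic $c$ is singular along it.

{\rm 2)} The quadric $q$ cuts out a reduced divisor $R\subset X_p$, contained in $Z$. Its singular locus is the smooth curve $\Gamma=R\cap K$, along which it has transversal $A_1$-singularities. The complement $R\smallsetminus\Gamma$ is the set of smooth points of $Z$ whose tangent space contains $p$.
\end{prop}

Let $\cH\subset\Hilb^2(Z)$ be the closure of the set of pairs of distinct points. A tangent vector to $Z$ at $L\oplus L^{-1}$, with $L\in J^0$, has an image $m\in W_+\otimes W_-$. We call $\rk(m)$ the \emph{rank} of the corresponding subscheme of length $2$.

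\begin{lemm}\label{local}
The subschemes of rank $2$ belong to $\cH$, and those of rank $3$ do not. The union $\cH^0$ of $\Hilb^2(Z\smallsetminus K)$ and of the set of subschemes of rank $2$ is open in $\cH$ and smooth. Near a subscheme of rank $2$, there is a submersion $\varphi:\cH^0\to\mathfrak{sl}_2$ such that the nonreduced subschemes are defined by $\det\varphi=0$, and those which meet $K$ by $\varphi=0$.
\end{lemm}

\begin{proof}
We work in $\C^4\times Y$ and view the elements of $W_+\otimes W_-$ as matrices. Write a pair of points as $(u\pm tu',w\pm tm)$, where one coordinate of $(u',m)$ is set equal to $1$. Then $u$, $w$, $(u',m)$ and $t^2$ are coordinates on $\Hilb^2(\C^{13})$. We restrict to the open set where $\rk(m)\ge2$.

Suppose that $t\ne0$ and that both matrices $w\pm tm$ have rank $\le1$. Then $m$ has rank $2$, and both matrices vanish on its kernel and take values in its image. Hence $w=\varphi m$ for an endomorphism $\varphi$ of the plane $\im(m)$, and the condition is that $\varphi$ have eigenvalues $\pm t$.

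Passing to the closure, we find that $\cH$ is parametrized by $u$, by $(u',m)$ with $\rk(m)=2$, and by $\varphi\in\mathfrak{sl}(\im(m))$, with $t^2=-\det\varphi$. All the assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
The lines spanned by the elements of $\cH\smallsetminus\cH^0$ are of three kinds. Those which join $K$ to another point of $Z$ sweep out a set of dimension at most $4+9+1=14$. Those of rank $\le1$ sweep out a set of dimension at most $4+9=13$. The others lie in $256$ hyperplanes, by (c). None of them contains a general $p$.

It follows that the projective variety $X=\{\xi\in\cH\mid p\in\langle\xi\rangle\}$ is contained in $\cH^0$. Let $\cU\subset V\otimes\cO_{\cH^0}$ be the tautological subbundle of rank $2$. Then $X$ is the zero locus of a general section of the globally generated bundle $V/\cU$. It is thus smooth, of pure dimension $18-14=4$, and transverse to the strata of Lemma \ref{local}. In particular, pairs of distinct points are dense in $X$.

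For such a pair $\xi$, the restriction of $Q$ to the line $\langle\xi\rangle$ is the square of the equation of $\xi$. By density this holds for all $\xi\in X$. By (\ref{quartic}), if the line meets $\Pi$ at $[v]$, the equation of $\xi$ is
\begin{equation}\label{xi}
t^2+q(v)/2=0.
\end{equation}
So $\xi$ is recovered from $[v]$ by a morphism, and $X\to\Pi$ is a closed embedding with image $X_p$. By (\ref{xi}), $R$ is the divisor of nonreduced subschemes, and such a subscheme is supported at $[v]$. Part 2) now follows from Lemma \ref{local} and transversality.

The derivatives of $Q$ in the directions of $\Pi$ vanish at the two points $v\pm tp$. Subtracting, we get $t\,dc(v)=0$. Hence $c$ is singular along $X_p$.

Finally, let $D\to X_p\smallsetminus\Gamma$ be the double cover defined by (\ref{xi}). It is the zero locus of a section of $V/\cU$ on the blow-up of the diagonal in $(Z\smallsetminus K)^2$. On $D$, the two pull-backs of $H$, the exceptional divisor $\{t=0\}$, and $\det(V/\cU)$ all have class $h$. Adjunction gives
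$$c_1(\omega_D)=(-4-4+8+1)h=h,$$
as an equality of divisor classes. This is also the class of the ramification divisor. Since $\Gamma$ has codimension $3$, the canonical bundle of $X_p$ is torsion.
\end{proof}

\begin{rema}
For a Fano variety of dimension $n$ and index $k$, the same computation gives the canonical class $(n-1-2k)h$. For $\SU_C(2)$, this vanishes exactly in genus $4$.
\end{rema}

\section{The curve $\Gamma$}\label{s3}

Let $\widetilde\Gamma\subset J^0$ be the inverse image of $\Gamma$. It is an \'etale double cover of $\Gamma$.

\begin{prop}\label{curve}
Let $p$ be general.

{\rm 1)} The curve $\widetilde\Gamma$ is a complete intersection of three ample divisors in $J$. The fourfold $X_p$ is nonempty and connected.

{\rm 2)} The curve $\Gamma$ spans $\Pi$, and $h^0(\Pi,\cI_\Gamma(2))\le20$.

{\rm 3)} The subvariety $\widetilde\Gamma\subset J$ determines $p$.
\end{prop}

We first find the tangent spaces of $Z$ along $K$. For $M\in\Pic^3(C)$, let $\Lambda_M\subset\P(V)$ be the hyperplane of divisors passing through $M$.

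\begin{lemm}\label{tangent}
For $L\in J^0$, the embedded Zariski tangent space of $Z$ at $L\oplus L^{-1}$ is $\Lambda_{L\otimes g_1}\cap\Lambda_{L\otimes g_2}$.
\end{lemm}

\begin{proof}
We have $\Lambda_M=\Lambda_{M'}$ only when $M'$ is $M$ or $\omega_C\otimes M^{-1}$. As $g_1\ne g_2$ and $L^2\ne\cO_C$, our two hyperplanes are distinct. The tangent space has dimension $13$, so it is enough to show that each of them contains it.

Put $M=L\otimes g_i$. The divisor $\Lambda_M\cap Z$ is defined by the determinant of the cohomology of $E\otimes M$. On the Luna slice, this is the determinant of a square matrix of size $n=h^0(g_i)+h^0(L^2\otimes g_i)\ge2$. The matrix vanishes at the origin, and its linear part is given by cup-product.

The cotangent space of $Z$ is $H^1(\cO_C)^*\oplus(W_+\otimes W_-)^*$. We must therefore check that the determinant has no linear term and no term in $W_+^*\otimes W_-^*$. This is clear if $n\ge3$. If $n=2$, the linear part of the matrix is the cup-product $H^0(g_i)\to H^1(g_i)$, which only involves the component in $H^1(\cO_C)$.
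\end{proof}

Fix a point $o\in C$ and a Poincar\'e bundle on $J\times C$ which is trivial along $J\times\{o\}$. Its first Chern class $\eta$ satisfies $\eta^2=-H\cdot[o]$. The spaces $W_\pm$ are the fibers of vector bundles $\cW_\pm$ on $J^0$, and Grothendieck--Riemann--Roch gives
\begin{equation}\label{chW}
\ch(\cW_\pm)=3+2H.
\end{equation}

\begin{proof}[Proof of Proposition \ref{curve}]
Let $A_i$ be the pull-back of $\cO(2\Theta)$ to $J$ by $L\mapsto L\otimes g_i$. Then $A_1=H\otimes P$ and $A_2=H\otimes P^{-1}$, where $P\in\Pic^0(J)$ corresponds to $g_1\otimes g_2^{-1}$. The canonical curve has bidegree $(3,3)$ in $\P^1\times\P^1$, and $H^0(\cO(2,-2))=H^1(\cO(-1,-5))=0$. Hence $g_1^2\ne g_2^2$, so $P$ and $P^2$ are nontrivial and have no cohomology.

The vector $p$ gives sections $a_i$ of $A_i$, which are exchanged by the involution $-1$ of $J$. Let $S$ be their common zero locus. For $p$ general, it is a smooth connected surface contained in $J^0$. We have the Koszul resolution
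\begin{equation}\label{koszul}
0\to H^{-2}\to A_1^{-1}\oplus A_2^{-1}\to\cI_S\to0.
\end{equation}
An anti-ample line bundle on $J$ has cohomology only in degree $4$. We obtain
\begin{equation}\label{coh}
V^*\xrightarrow{\ \sim\ }H^0(S,H),\qquad H^0(S,P)=0,\qquad H^0(J,\cI_S\otimes A_1)=\C a_1.
\end{equation}

1) By Lemma \ref{tangent}, $S$ is the locus where the Zariski tangent space contains $p$. On $S$, the vector $p$ thus defines a section $m$ of $\cW_+\otimes\cW_-\otimes H^{-1}$. By Lemma \ref{local}, $\widetilde\Gamma$ is the locus where $m$ has rank $2$.

The pairs $(L,p)$ with $p$ in the affine tangent space form a vector bundle over $J^0$, and it surjects onto $\cW_+\otimes\cW_-\otimes H^{-1}$. By generic smoothness of its projection to $V$, the section $m$ never has rank $\le1$, and $\widetilde\Gamma$ is the divisor of $\det(m)$. By (\ref{chW}), its class on $S$ is numerically $2H+2H-3H=H$.

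The hyperplane $\Pi$ contains $\Gamma$, and by (\ref{coh}) it does not contain the image of $S$. Hence $\widetilde\Gamma$ is the divisor cut out on $S$ by $\Pi$. It is therefore a complete intersection of ample divisors, and is nonempty and connected.

The varieties $X_p$ are the general fibers of a morphism from an irreducible variety, namely a $\P^1$-bundle over $\cH$. Monodromy permutes their connected components transitively, and it fixes the one which contains $\Gamma$. So $X_p$ is connected.

2) By (\ref{coh}), the only hyperplane containing $\Gamma$ is $\Pi$. For the same reason, any quadric containing $\Gamma$ can be modified by a multiple of the equation of $\Pi$ so as to vanish on $S$. By (b), the quadrics which vanish on $S$ inject into the even part of $H^0(J,\cI_S\otimes H^2)$. From (\ref{koszul}) we get an exact sequence
$$H^0(A_2)\oplus H^0(A_1)\to H^0(\cI_S\otimes H^2)\to H^1(\cO_J).$$
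The involution exchanges the two summands on the left. The even part in the middle therefore has dimension at most $16+4=20$.

3) A section of $A_1$ vanishing on $\widetilde\Gamma$ vanishes on $S$, because $H^0(S,P)=0$. It is then a multiple of $a_1$, which determines $p$.
\end{proof}

\section{The Hilbert polynomial of $X_p$}\label{s4}

The aim of this section is the following computation.

\begin{prop}\label{numbers}
For $p$ general, we have $h^4=108$ and $c_2(X_p)h^2=180$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th1}, assuming Proposition \ref{numbers}]
By Propositions \ref{smooth} and \ref{curve}, $X_p$ is a smooth connected fourfold with torsion canonical bundle, and it spans $\P^{14}$. Kodaira vanishing and Riemann--Roch give
$$15\le h^0(X_p,h)=\chi(\cO_{X_p})+\frac{108+180}{24}=\chi(\cO_{X_p})+12.$$
So $\chi(\cO_{X_p})\ge3$. By the decomposition theorem (\cite{be1}), some finite \'etale cover of $X_p$ has a torus factor, or is Calabi--Yau, or is hyper-K\"ahler, or is a product of two K3 surfaces. The value of $\chi(\cO)$ is $0$, $2$, $3$, $4$ respectively. The cover is thus trivial, and we are in one of the last two cases.

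On a product of two K3 surfaces, $h^4=6h_1^2h_2^2$ is divisible by $24$, and $108$ is not. Hence $X_p$ is hyper-K\"ahler and $h^0(X_p,h)=15$.
\end{proof}

We will obtain Proposition \ref{numbers} from a resolution of the divisor $R$, which is a zero locus in the blow-up of $Z$ along $K$. We remove the $256$ special points from $Z$ throughout. Every class that we integrate will be a multiple of $H$, so the integral is taken over a general hyperplane section, which avoids these points. Cohomology has rational coefficients.

Let $\cM$ be the stack of semistable bundles with trivialized determinant, with the automorphisms $\pm1$ divided out. The adjoint bundle and the projectivization of the universal bundle $\cE$ are defined on $\cM\times C$. The K\"unneth decomposition
$$c_2(\ad\cE)=4H[o]-\beta+4\psi,\qquad \psi^2=\gamma[o],$$
defines the usual classes $\beta$ and $\gamma$, of codimensions $2$ and $3$. The tangent complex $T$ of $\cM$ has fiber $R\Gamma(C,\ad E)[1]$. By Grothendieck--Riemann--Roch,
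$$\ch(T)=3f(\beta)+4Hf'(\beta)-8\gamma f''(\beta),\qquad f(\beta)=1+2\cosh\sqrt\beta.$$
Up to codimension $6$, this gives
\begin{equation}\label{cT}
c(T)^{-1}=(1-\beta)^{-3}\exp\Bigl(-4H+\frac{8\gamma-4H\beta}3+\frac{16\beta\gamma-4H\beta^2}5\Bigr).
\end{equation}

Following Kirwan (\cite{ki}), blow up the locus of split bundles in $\cM$ and remove the unstable points. We get a smooth Deligne--Mumford stack $\widetilde\cM$. In the slice of (c), its map to $W_+\oplus W_-$ is
$$(\varepsilon,a,b)\mapsto(\varepsilon a,\varepsilon b),\qquad a\ne0,\quad b\ne0.$$
Let $\tau$ be the class of the exceptional divisor $\{\varepsilon=0\}$, along which the stabilizers have order $2$. The coarse space of $\widetilde\cM$ is the blow-up $\widetilde Z$ of $Z$ along $K$, which is smooth. Its exceptional divisor has class $2\tau$, and has the \'etale double cover
$$\Sigma=\P(\cW_+)\times_{J^0}\P(\cW_-).$$

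Let $x$ and $y$ be the two relative hyperplane classes on $\Sigma$. On the split locus, the nonzero Chern roots of $\ad\cE$ are $\pm(\sigma+2\eta)$, where $\sigma$ is the class of the character of weight $1$. The normal bundle of this locus has Chern character
$$\nu=(3+2H)(e^\sigma+e^{-\sigma}).$$
Since $a$ and $b$ do not vanish, we have on $\Sigma$
$$\tau=-\frac{x+y}2,\qquad\sigma=\frac{x-y}2,\qquad\beta=\sigma^2,\qquad\gamma=-H\sigma^2.$$

The classes that we need on $\widetilde\cM$ have the form
$$F=g(H,\beta,\gamma)+\tau\, r(H,\sigma^2,\tau),$$
where $g$ and $r$ are polynomials and the second term is a push-forward from the exceptional divisor. Substituting the four formulas above gives a polynomial in $H$, $x$, $y$. We denote it by $F(x,y)$ and call it the \emph{local form} of $F$. This construction is compatible with products.

Let $\cP$ be the Hecke variety (\cite{nr}). It parametrizes pairs $(E,\ell)$, where $E$ is semistable and $\ell\subset E_o$ is a line which lies in no line subbundle of degree $0$. It is smooth and projective, of dimension $10$. Let $\mu$ be the first Chern class of $\ell^*\otimes(E_o/\ell)$, and put
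$$\langle g\rangle=\frac12\int_{\cP}\mu\, g.$$
Comparisons of the following kind are made in general in \cite{jkkw}; we give a direct proof.

\begin{lemm}\label{integral}
Let $F$ be as above, of codimension $9$, with $g$ and $r$ divisible by $H$. Then
$$\int_{\widetilde Z}F=\langle g\rangle-\frac12\int_\Sigma\frac{F(x,y)-F(-y,y)}{x+y}.$$
\end{lemm}

\begin{proof}
The formula holds for $F=\tau r$, since both sides equal $\frac14\int_\Sigma r$. Assume $F=g$, and write $g(\sigma)$ for its local form. On the $\P^1$-bundle $\widetilde\cP=\P(\cE_o)$ over $\widetilde\cM$, we have $\int_{\widetilde Z}g=\frac12\int_{\widetilde\cP}\mu g$.

The birational map $\widetilde\cP\dashrightarrow\cP$ is defined outside the locus $B$ where $E=L\oplus L^{-1}$ and $\ell=L_o$. This locus is a copy of $\Sigma$ with stabilizers of order $2$. It has equations $\varepsilon=z=0$, where $z$ is the slope of $\ell$. Its normal bundle has Chern roots $\tau$ and $-\sigma$, and $\mu|_B=-\sigma$.

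Blow up $B$, with exceptional divisor $G$, and replace $\cE$ by the kernel of its projection to $L^{-1}$ along $G\times C$. Writing $\varepsilon=e\varepsilon'$ and $z=ez'$, this replaces $(\varepsilon a,\varepsilon b,z)$ by $(e^2\varepsilon'a,\varepsilon'b,z')$. Since $(\varepsilon',z')\ne(0,0)$, the new family defines a birational morphism to $\cP$.

The modification subtracts $G$ from the Chern root of $L^{-1}$, so it replaces $\sigma$ by $\sigma+G$. With $k(\sigma)=\sigma g(\sigma)$, the class $\mu g$ therefore increases by $k(\sigma)-k(\sigma+G)$. For $n\ge1$, the class $-G^n$ pushes forward to $\sum_{i+j=n-2}\tau^i(-\sigma)^j$ on $B$. Hence the increase pushes forward to the second divided difference of $k$ at the points $\sigma$, $\sigma+\tau$, $0$, which is $(g(\sigma+\tau)-g(\sigma))/\tau$. We get
$$\langle g\rangle-\int_{\widetilde Z}g=\frac14\int_\Sigma\frac{g(\sigma+\tau)-g(\sigma)}\tau.$$
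As $\sigma+\tau=-y$, this is the required formula.
\end{proof}

The numbers $\langle g\rangle$ come from the moduli space $\cN$ of stable bundles of rank $2$ with determinant $\cO_C(o)$. The variety $\cP$ is a $\P^1$-bundle over $\cN$, with relative tangent class $-\mu$. Under the Hecke transformation, $\beta$ and $\gamma$ are the pull-backs of the classes of the same name on $\cN$. We have $\mu^2=\beta$ and $2H=\alpha-\mu$, where $\alpha$ is the ample generator of $\Pic(\cN)$. For $m+2n+3l=9$, this gives
$$\langle H^m\beta^n\gamma^l\rangle=-2^{-m}\sum_j\binom m{2j}\int_{\cN}\alpha^{m-2j}\beta^{n+j}\gamma^l.$$
Thaddeus' formula (\cite{th}) reads, in genus $4$,
$$\int_{\cN}\alpha^m\beta^n\gamma^l=(-1)^l\,\frac{4!\,m!}{(4-l)!\,i!}\,2^{6-l}(2^i-2)B_i,\qquad i=m+l-3,$$
where $B_i$ is the Bernoulli number and the integral is $0$ if $i<0$. We obtain the following values.
$$
\begin{array}{c|r|r}
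(m,n,l)&\int_{\cN}\alpha^m\beta^n\gamma^l&\langle H^m\beta^n\gamma^l\rangle\\ \hline
(9,0,0)&47616&96\\
(7,1,0)&-6272&-56\\
(5,2,0)&1280&80\\
(3,3,0)&-384&48\\
(1,4,0)&0&0\\
(6,0,1)&1792&32\\
(4,1,1)&-512&-64\\
(2,2,1)&256&-64\\
(3,0,2)&192&48\\
(1,1,2)&-192&96
\end{array}
$$

The tangent bundle of $Z\smallsetminus K$ extends on $\widetilde Z$ to a subbundle $T'$ of the pull-back of $T_{\P(V)}$. In the local model, its fiber is $\C^4\oplus(a\otimes W_-+W_+\otimes b)$.

\begin{lemm}\label{chern}
The classes $\ch(T')$ and $\ch(T_{\widetilde Z})$ have the form considered above, with $g=\ch(T)$. Their local forms are
\begin{align*}
\ch(T')(x,y)&=4+(3+2H)(e^{-x}+e^{-y})-e^{-x-y},\\
\ch(T_{\widetilde Z})(x,y)&=2+(3+2H)(e^x+e^y)+e^{-x-y}.
\end{align*}
\end{lemm}

\begin{proof}
The local form of $\ch(T)$ is $3+\nu$. Apart from the factor $\C^4$, the pull-back of $T$ to $\widetilde\cM$ is locally the quotient of $W_+\oplus W_-$ by the section $\varepsilon(a,-b)$. The differential $T\to T'$ is
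$$(a',b')\mapsto\varepsilon(a'\otimes b+a\otimes b').$$
Its kernel and cokernel are vector bundles on $\{\varepsilon=0\}$, with Chern characters $e^\tau$ and $(\nu-e^\tau)e^\tau$. Therefore
$$\ch(T')=\ch(T)+\nu(e^\tau-1)-(e^{2\tau}-1).$$
For the tangent bundle of $\widetilde Z$, the blow-up $\widetilde\cM\to\cM$ adds $\nu(e^{-\tau}-1)+e^\tau-1$ to $\ch(T)$, and the ramified map $\widetilde\cM\to\widetilde Z$ adds $e^{2\tau}-e^\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{numbers}]
The bundle $N=(T_{\P(V)}/T')\otimes H^{-1}$ on $\widetilde Z$ is a quotient of $V\otimes\cO$ of rank $6$. Let $\widetilde R$ be the zero locus of its section $p$. For $p$ general, it is a smooth threefold transverse to the exceptional divisor. It is projective, because $p$ is not in the Zariski tangent space at any of the $256$ special points. By Proposition \ref{smooth}, it is a resolution of $R$.

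The class of $\widetilde R$ is $c_6(N)$, the term of codimension $6$ in $(1+H)^{15}c(T')^{-1}$. We claim that
\begin{equation}\label{two}
\int_{\widetilde R}H^3=216,\qquad\int_{\widetilde R}H(\beta+\tau^2)=-168.
\end{equation}

We apply Lemma \ref{integral}. By (\ref{cT}), the term $g_6$ of codimension $6$ in $(1+H)^{15}c(T)^{-1}$ is given by
\begin{multline*}
45\,g_6=2581H^6+23155H^4\beta+11974H^2\beta^2+450\beta^3\\
+17320H^3\gamma+5384H\beta\gamma+160\gamma^2.
\end{multline*}
The table yields
$$\langle H^3g_6\rangle=3288,\qquad\langle H\beta g_6\rangle=18776.$$

By Lemma \ref{chern}, the local form of $c(T')^{-1}$ is $(1-x-y)s(x)s(y)$, where
$$s(x)=(1-x)^{-3}\exp\Bigl(\frac{-2H}{1-x}\Bigr).$$
The local form of $\beta+\tau^2$ is $y^2+(x+y)(x-y)/2$. Its second summand contributes nothing to the integral over $\Sigma$, by the symmetry between $x$ and $y$. The two correction terms are therefore
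$$\frac12\int_JH^3(1+H)^{15}I_0\qquad\text{and}\qquad\frac12\int_JH(1+H)^{15}I_2,$$
where $I_j$ is the push-forward from $\Sigma$ of
$$y^js(y)\Bigl(s(x)-\frac{s(x)-s(-y)}{x+y}\Bigr).$$

By (\ref{chW}), both $x^{2+i}$ and $y^{2+i}$ push forward to $(-2H)^i/i!$. By Vandermonde's identity, the push-forward in $x$ acts by
\begin{align*}
x^ms(x)&\longmapsto\sum_{n\ge\max(0,m-2)}\binom{2n+4-m}{n+2}\frac{(-2H)^n}{n!},\\
\frac{s(x)-s(-y)}{x+y}&\longmapsto\sum_{m,n\ge0}\binom{2n+5+m}{n+2}(-y)^m\frac{(-2H)^n}{n!}.
\end{align*}
Applying the first formula also in $y$, we find
\begin{align*}
I_0&=(36-480H)-(36-464H)+\cdots=-16H+\cdots,\\
I_2&=(6-88H+640H^2-3104H^3)\\
&\qquad-(10-120H+780H^2-\tfrac{10696}3H^3)+\cdots\\
&=-4+32H-140H^2+\tfrac{1384}3H^3+\cdots.
\end{align*}
Since $\int_JH^4=384$, the corrections are $192\cdot(-16)=-3072$ and $192\cdot(-\frac{296}3)=-18944$. This proves (\ref{two}).

We have $\ch(T_{\widetilde R})=\ch(T_{\widetilde Z})-16+e^{-H}(1+\ch(T'))$. Lemma \ref{chern} gives
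$$c_1(\widetilde R)=-2H,\qquad c_2(\widetilde R)=H^2-6(\beta+\tau^2)+4H\tau.$$
The exceptional divisor of $\widetilde R$ maps to the curve $\Gamma$, so $\int_{\widetilde R}H^2\tau=0$. As $R$ has rational singularities, we get
$$\chi(\cO_R)=\frac1{24}\int_{\widetilde R}c_1c_2=-\frac{216+6\cdot168}{12}=-102.$$

On the other hand, $R\in|2h|$. Thus $2h^4=216$, and Riemann--Roch on $X_p$ gives
$$-102=\chi(\cO_{X_p})-\chi(\cO_{X_p}(-2))=-\frac{16h^4+4c_2(X_p)h^2}{24}.$$
Hence $h^4=108$ and $c_2(X_p)h^2=180$.
\end{proof}

\section{The fourfolds $X_p$ form a locally complete family}\label{s5}

The general pairs $(C,p)$ are parametrized by a smooth irreducible variety $\mathcal B$ of dimension $24$, over which the $(X_p,h)$ form a smooth polarized family. The universal deformation space of $(X_p,h)$ is smooth of dimension $b_2(X_p)-3$ (\cite{be1}).

\begin{prop}\label{complete}
We have $b_2(X_p)=23$. At a general point of $\mathcal B$, the classifying map to the deformation space of $(X_p,h)$ is a submersion, and $h^0(\Pi,\cI_{X_p}(2))=15$.
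\end{prop}

\begin{proof}
Let $\mathcal F$ be the germ of the fiber of the classifying map at a general point. It is smooth, and the polarized family over it is trivial. We may thus identify all its members with one fourfold $X\subset\Pi=|h|^*$. Each $b\in\mathcal F$ gives a quadric $q_b$, a divisor $R_b\subset X$, and its singular curve $\Gamma_b$.

We claim that the map $b\mapsto R_b$ has countable fibers. The divisor $R_b$ determines $\Gamma_b$, hence its \'etale double cover $\widetilde\Gamma_b$ up to finitely many choices. By Proposition \ref{curve}.1), $J$ is a quotient of the Jacobian of $\widetilde\Gamma_b$. An abelian variety has countably many quotients, each with countably many principal polarizations. By the Torelli theorem, this leaves countably many curves $C$.

For each of them, there are countably many maps $\widetilde\Gamma_b\to J$ up to translation. Compatibility with the involutions fixes the translation up to $J[2]$. Finally, the image determines $p$, by Proposition \ref{curve}.3). This proves the claim.

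It follows that $b\mapsto R_b\in|2h|$ is an immersion at a general point of $\mathcal F$. Since $q_b|_X$ vanishes to order $2$ along the moving curve $\Gamma_b$, every first derivative of $q_b$ with respect to $b$ vanishes on $\Gamma_b$. The tangent space of $\mathcal F$ therefore injects into
$$H^0(\Pi,\cI_{\Gamma_b}(2))\big/\bigl(H^0(\Pi,\cI_X(2))\oplus\C q_b\bigr).$$

By Proposition \ref{numbers}, $h^0(X,2h)=3+72+30=105$. So $X$ lies on at least $120-105=15$ independent quadrics. With Proposition \ref{curve}.2), we get
$$24-(b_2(X)-3)\le\dim\mathcal F\le20-h^0(\cI_X(2))-1\le4.$$
Guan proved that $b_2\le23$ for every hyper-K\"ahler fourfold (\cite{gu}). All these inequalities are thus equalities.
\end{proof}

It remains to distinguish our family from that of Beauville and Donagi. We use the cubic $c$ of (\ref{quartic}).

\begin{lemm}\label{hessian}
For $(C,p)$ general, the Hessian matrix of $c$ has rank at least $14$ at some zero of $c$.
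\end{lemm}

\begin{proof}
A theta structure gives coordinates $x_a$ on $V$, indexed by $a\in\F_2^4$. The monomials which occur in Heisenberg-invariant quartics are the $x_ax_bx_{a'}x_{b'}$ with $a+b+a'+b'=0$. We first show that all of them occur in $Q$ when $C$ is general.

The space $\Sym^2V^*$ is the sum of $136$ distinct characters of the Heisenberg group, indexed by the even theta characteristics. The squares of the corresponding quadrics span the $51$-dimensional space of invariant quartics. The normalizer of the Heisenberg group permutes the $136$ characters doubly transitively. The associated monomial representation thus has at most two irreducible constituents, and its quotient of dimension $51$ is irreducible.

The span of the quartics $Q$, for all curves with theta structure, is stable under the normalizer. Hence it is the whole space. The moduli space of curves with theta structure is irreducible, because the mapping class group surjects onto $\mathrm{Sp}_8({\bf Z})$. So none of the coefficients vanishes at its general point.

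Now take for $p$ the coordinate point $e_0$. It is not on $Q$, its polar hyperplane is $\{x_0=0\}$, and
$$c=\sum\lambda_{\{a,b,a+b\}}\,x_ax_bx_{a+b},$$
where the sum runs over the $35$ lines of $\P^3(\F_2)$ and no coefficient is zero. For $a\ne0$, the cubic $c$ vanishes at $e_a$. Seven lines pass through $a$, so the Hessian has rank $14$ there. The property in the lemma is open in $p\notin Q$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Proposition \ref{complete} and \cite{fwz}, $X_p$ is of $K3^{[2]}$-type. Its Fujiki constant is $3$ and $h^4=108=3\cdot6^2$. So $h$ has square $6$, and is primitive. By Proposition \ref{complete}, $\mathcal B$ dominates one of the two moduli spaces of square $6$, with general fibers of dimension $4$.

Suppose that the divisibility is $2$. Then the general $X_p$ is the variety of lines on a cubic fourfold, in its Pl\"ucker embedding $X_p\subset G(2,6)\subset\P^{14}$ (\cite{bd}). It lies on exactly $15$ independent quadrics, which must be the Pl\"ucker quadrics. The partial derivatives of $c$ vanish on $X_p$ by Proposition \ref{smooth}, hence on $G(2,6)$. Thus $c$ vanishes on the secant variety of $G(2,6)$, and is a multiple of the Pfaffian.

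The Hessian of the Pfaffian has rank $10$ at a skew form of rank $4$, hence rank at most $10$ at all its zeros. This contradicts Lemma \ref{hessian}, so the divisibility is $1$.

Finally, $c$ is nonzero by Lemma \ref{hessian} and singular along $X_p$. It is therefore the Coble cubic of \cite{prrs}.
\end{proof}

\section{Further comments and questions}

Our proof detects the symplectic form of $X_p$ through $\chi(\cO_{X_p})$ and gives no formula for it. In \cite{bd} and \cite{dv}, the form comes from the middle cohomology of a Fano hypersurface. It would be interesting to find such a source here, or to express the form in terms of the two bundles which span a secant line.

By Theorem \ref{th2}, a general fourfold $X$ of square $6$ and divisibility $1$ carries a $4$-dimensional family of curves $\Gamma$. The Prym variety of each cover $\widetilde\Gamma\to\Gamma$ surjects onto a Jacobian of dimension $4$. Is the total space of this family of Jacobians symplectic, with Lagrangian fibers?

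Finally, we assumed that $p$ does not lie on the join of $K$ and $Z$. On this join, fact (c) suggests that $X_p$ acquires the singularity of a general hyperplane section of $Y$ through its vertex. This is the singularity obtained by contracting a Lagrangian plane. We expect, but have not proved, that the join maps to a divisor in the period space along which such a contraction occurs.

\end{document}
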